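# Asymptotic Fermat for signatures $(2r,3r,p)$ using the modular approach and Eisenstein descent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $r\ge 7$ be a prime. We prove that $x^{2r}+y^{3r}=z^p$ has no solution in non-zero coprime integers once the prime $p$ is sufficiently large. No condition is placed on class numbers, on the residue class of $p$, or on the solution. We attach to a solution an elliptic curve over $\mathbb Q(\zeta_r)$ that is isogenous to its complex conjugate. We then show that level lowering can only produce a form with complex multiplication. Such forms come from the trivial solutions, and we eliminate them by a descent on the Jacobians of Cartan modular curves.

## 1. Introduction

A solution in integers of the generalized Fermat equation
$$x^m+y^n=dz^p,\qquad 1/m+1/n+1/p<1,$$
is *primitive* if $\gcd(x,y)=1$ and *non-trivial* if $xyz\neq0$. For a fixed signature $(m,n,p)$ there are finitely many primitive solutions, by Darmon and Granville [8]. The asymptotic problem is to fix $m,n,d$ and solve the equation for all large primes $p$.

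The modular method attaches a Frey curve to a solution, lowers the level of its mod $p$ representation, and tries to eliminate the resulting newforms. The last step meets two difficulties.

* As $(m,n)$ ranges over an infinite family, the spaces of newforms cannot be computed.
* Trivial solutions exist for every $p$. Their newforms cannot be eliminated by comparing local information.

For $d=1$ the second difficulty has been overcome for a few small pairs of exponents. Building on Darmon and Merel [9], Ellenberg [11] solved $x^4+y^2=z^p$ for large $p$, and Bennett and Chen [1] solved $x^2+y^6=z^p$. See [6] for a recent study of the trivial solutions in general.

The infinite family studied most is
$$U^r+V^r=dz^p, \tag{1}$$
for which Freitas [12] constructed Frey curves over cyclotomic fields; see also [2]. Results for varying $r$ keep the trivial solutions away by a hypothesis. Mocanu [24] takes $d=1$ and $2\mid z$, with conditions on $r$ that include an odd narrow class number. Freitas and Najman [14] assume that $2$ or $r$ divides $U+V$, and treat a positive density of exponents. The preprint [30] treats odd $z$ divisible by $r$. Freitas [13] needs no local condition, for infinitely many suitably chosen $d$.

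This paper overcomes both difficulties for the signatures $(2r,3r,p)$.

### 1.1. Our results

**Theorem 1.** *Let $r\ge7$ be a prime. Let $d\not\equiv2\pmod4$ be a positive integer with no prime factor congruent to $0$ or $1$ modulo $r$, for example $d=1$. There is a constant $B_{r,d}$ such that, for every prime $p>B_{r,d}$, the equation*
$$x^{2r}+y^{3r}=dz^p$$
*has no non-trivial primitive solution.*

**Corollary 2.** *For $r$ and $d$ as in Theorem 1, there are only finitely many $(x,y,z,n)$ with $n\geq2$, $xyz\ne0$, $\gcd(x,y)=1$ and $x^{2r}+y^{3r}=dz^n$.*

We deduce Theorem 1 from a statement about signature $(r,r,p)$.

**Theorem 3.** *Let $r\ge7$ be a prime and $d$ a positive integer with no prime factor congruent to $1$ modulo $r$. For all sufficiently large primes $p$, equation (1) has no non-trivial primitive solution in any of the following cases:*

* **(a)** *$V$ is an even cube;*
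* **(b)** *$V$ is an even square;*
* **(c)** *$V$ is a square, $4\mid U+V$ and $r\nmid U+V$.*

The trivial solution $(1,0,1)$ for $d=1$ satisfies (a) and (b). We separate it from the non-trivial solutions with the next theorem. The notation is explained in §1.2.

**Theorem 4.** *Let $L$ be a CM field and $e$ a prime. The following holds for all primes $p$ that are large in terms of $L$ and $e$. Let $E/L$ be an elliptic curve without complex multiplication that admits an isogeny $\bar E\to E$ of degree $e$. Suppose that the image of $\mathbb P\bar\rho_{E,p}$ normalizes a Cartan subgroup. Then $j(E)$ is integral at every prime of $L$ that is unramified over $\mathbb Q$ and does not divide $2$.*

For imaginary quadratic $L$, results of this kind are due to Ellenberg [11] and were refined by Le Fourn [22]. They obtain a quotient of rank zero from the non-vanishing of one twisted $L$-value. Over $\mathbb Q(\zeta_r)$ that approach would need non-vanishing for all odd characters modulo $r$ at once.

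We use instead the Eisenstein descent of Mazur [23], which Gross and Lubin [17] first applied at level $p^2$. The Frey curves are modelled on those of [11] and [1]. Frey curves isogenous to a conjugate also appear in [12]. The idea of passing from the newform to a fixed elliptic curve comes from Freitas and Siksek [15].

**Remark 5.** We do not solve (1) for unrestricted $V$, and we do not compute $B_{r,d}$. The case $r=5$ is not covered; in particular, the modularity theorem we use requires $\zeta_5\notin L$.

### 1.2. Notational conventions

For a CM field $L$, let $K$ be its maximal totally real subfield and $\iota$ its complex conjugation. We write $\bar A$, $\bar E$, $\bar P$ for the conjugates of a number, a curve and a point over $L$. Outside Section 4 we take $L=\mathbb Q(\zeta)$ with $\zeta=\zeta_r$.

Let $E/L$ have no complex multiplication, and let $\nu:\bar E\to E$ be an isogeny over $\overline{\mathbb Q}$ of degree prime to $p$. Let $\sigma\in G_K\setminus G_L$ act on $T_pE$ by $\nu\circ\sigma$. This extends the projective action of $G_L$ to a homomorphism
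$$\mathbb P\rho_{E,p}:G_K\to \mathrm{PGL}_2(\mathbb Z_p).$$
The extension is unique, even with values in $\mathrm{PGL}_2(\overline{\mathbb Q}_p)$, because the image of $G_L$ has trivial centralizer. Its reduction modulo $p$ is $\mathbb P\bar\rho_{E,p}$.

We write $\omega$ for the mod $p$ cyclotomic character and for its Teichmüller lift. The completion of the maximal unramified extension of $\mathbb Q_\ell$ is $W_\ell$.

## 2. Constructing Frey elliptic curves

### 2.1. Factoring $U^r+V^r$

Let $(U,V,z)$ be a non-trivial primitive solution of (1) in one of the cases of Theorem 3. Put $e=3$ in case (a), and $e=2$ in cases (b) and (c). Write
$$V=v^e,\qquad A=U+\zeta V,\qquad \delta=\zeta^{-1}-\zeta,\qquad\text{so that}\qquad \bar A-A=\delta v^e .$$

The norm of $A$ is $(U^r+V^r)/(U+V)$. Every prime factor $q\neq r$ of this norm satisfies $q\equiv1\pmod r$, and so divides neither $U+V$ nor $d$. The conjugates of $A$ are pairwise coprime away from $r$. Hence the ideal $(A)$ is a $p$-th power away from $r$.

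In all three cases $|U|\ne|V|$. By Zsigmondy's theorem, at least one such prime $q$ exists.

### 2.2. The Frey curves

Up to quadratic twist, an elliptic curve with $j\neq0$ and a rational subgroup of order $e$ has the following model. The subgroup is generated by $(0,0)$, and $T$ is a coordinate on $X_0(e)$.

| $e$ | model | $T$ | $j$ |
|---|---|---|---|
| $2$ | $Y^2=X^3+aX^2+bX$ | $1-\dfrac{a^2}{4b}$ | $\dfrac{64(4T-1)^3}{T}$ |
| $3$ | $Y^2+aXY+bY=X^3$ | $1-\dfrac{a^3}{27b}$ | $\dfrac{27(T-1)(1-9T)^3}{T}$ |

For $e=2$, the quotient by the subgroup has coefficients $(-2a,\,a^2-4b)$. For $e=3$, it is the twist by $-3$ of the curve with coefficients $(a,\,a^3/27-b)$. In both cases, passing to the dual isogeny replaces $T$ by $1/T$.

The Frey curve $E/L$ is defined by
$$(a,b)=(2\delta v,\ \delta\bar A)\quad\text{if } e=2,\qquad\qquad (a,b)=(3\delta v,\ \delta^2\bar A)\quad\text{if } e=3 .$$

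### 2.3. Arithmetic invariants

For the Frey curve,
$$T=A/\bar A,\qquad \Delta=-64\,\delta^3A\bar A^2\ \ (e=2),\qquad \Delta=-27\,\delta^8A\bar A^3\ \ (e=3).$$
Let $\chi$ be the quadratic character of $G_L$ attached to $\sqrt2$ if $e=2$, and to $\sqrt{-3}$ if $e=3$.

**Proposition 6.**

1. *$E$ has potentially good reduction at the primes above $6r$.*
2. *At every other prime $w$, the curve $E$ is semistable and $p\mid \operatorname{ord}_w\Delta$. There is at least one prime of multiplicative reduction, and all such primes lie over rational primes $q\equiv 1\pmod r$.*
3. *The twist $\bar E\otimes\chi$ is $e$-isogenous to $E$ over $L$.*

*Proof.* The number $T$ is a unit above $6r$, which gives (1). If $w\nmid 6r$ divides $\Delta$, then it divides exactly one of $A$ and $\bar A$, and $c_4$ is a unit at $w$. So (2) follows from §2.1. For (3), substitute $\bar A-A=\delta v^e$ and $\bar\delta=-\delta$ into the formulas for the quotient. ∎

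In particular, $E$ has no complex multiplication.

## 3. Theoretical background

### 3.1. Image of inertia

Let an elliptic curve have potentially good reduction at $w$. Inertia then acts on its $\ell$-torsion through a finite group that is the same for all odd primes $\ell$ with $w\nmid\ell$. We call it the *inertia group* of the curve at $w$. It embeds in the automorphism group of the reduced curve.

**Lemma 7.** *In case (a), the inertia group of $E$ has order $4$ or $12$ at every prime above $3$. At some such prime it is the non-abelian group $\mathbb Z/3\rtimes\mathbb Z/4$.*

*Proof.* The first claim holds because $\operatorname{ord}_w\Delta=3$. Fix an embedding $L\subset W_3$. The points of order $2$ are the points $(-u^2,u^3)$ with $2u^3-au^2+b=0$. Putting $u=-\delta\bar A/t$ turns this equation into
$$t^3=2\delta\bar A^2\Bigl(1+\frac{3vt}{2\bar A}\Bigr). \tag{2}$$
It suffices to find an embedding for which (2) has no root in $W_3$.

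Let $\varphi$ be the Frobenius automorphism of $W_3$. For a unit $x$, put
$$D(x)=\frac{\varphi(x)-x^3}{3x^3}\bmod 3.$$
This is a homomorphism to $\overline{\mathbb F}_3$, and $D(1+3x)=x^3$. A root of (2) is a unit. If a root lies in $W_3$, applying $D$ to (2) gives
$$D(2)+D(\delta)+2D(\bar A)+V\delta/\bar A=0.$$
Since $V$ is a cube, $V^3\equiv V \pmod 9$. Put $u_1=(U-U^3)/3$. The last equation says that the residue of $\zeta^{-1}$ is a zero of
$$R(\xi)=-1+\frac{\xi^2}{(1-\xi^2)^2}+2\,\frac{u_1-UV\xi(U+V\xi)}{(U+V\xi)^3}+\frac{V(\xi-\xi^{-1})}{U+V\xi}\in\mathbb F_3(\xi).$$
At one of $\xi=\pm1$ we have $U+V\xi\neq0$, and there $R$ has a double pole. So $R\ne0$. We count its zeros.

* If $3\mid V$, then $R$ has degree $4$.
* If $3\nmid UV$, then $R$ has degree at most $6$ and vanishes at $\infty$.
* If $3\mid U$, then $R=\xi^2(1-\xi^2)^{-2}-\xi^{-2}+2u_1V\xi^{-3}$. This has degree at most $7$ and vanishes to order at least $3$ at $\infty$.

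Thus $R$ has at most $5$ finite zeros. As the embedding varies, $\zeta^{-1}$ takes $r-1\ge6$ different residues. ∎

At $2$ we need a finer invariant. Write a unit of $W_2$ as $u=u_0^2(1+2x)$, and put $\kappa(u)=x\bmod2$. Then $\kappa(u)$ depends only on $u$ modulo $4$, and $\kappa$ identifies the group of units modulo squares with $\overline{\mathbb F}_2$. For a root of unity $\xi\ne1$ of odd order,
$$\kappa(-1)=1,\qquad \kappa(1-\xi^2)=\frac{\xi}{1+\xi},\qquad \kappa(1+\xi^2)=\frac{\xi}{(1+\xi)^2}=\kappa(1-\xi^2)+\kappa(1-\xi^2)^2. \tag{3}$$

Consider any curve $Y^2=X^3+aX^2+bX$ over $W_2$ with $a\neq0$. Let $M$ be the field generated by the $X$-coordinates of its points of order $3$. It is generated by the cube roots of $\Delta=-64b^3T$ and the square roots of the three numbers $c_4-12\Delta^{1/3}$.

If $T$ is not a cube in $W_2$, then $3\mid[M:W_2]$. Otherwise the three numbers are
$$16b(1+3\tau-4\tau^3)=16b(1-\tau)(1+2\tau)^2,\qquad \tau^3=T.$$
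Modulo squares, $b$ equals $1-T$. Hence
$$M=W_2\bigl(\sqrt{b(1-\tau)}:\tau^3=T\bigr)=W_2\bigl(\sqrt{1+\tau+\tau^2}:\tau^3=T\bigr).$$
Suppose that these three square classes are classes of units. Their images under $\kappa$ have sum zero, so they are the roots of a polynomial $Z^3+s_2Z+s_3$. If $[M:W_2]=4$, the pair $(s_2,s_3)$ depends only on $M$.

**Lemma 8.** *Let $\eta$ be a primitive $r$-th root of unity, and let $S\in\overline{\mathbb F}_2$ be the residue of $\eta+\eta^{-1}$. Then $S\notin\mathbb F_4$, and the following hold.*

1. *If $T$ is a cube but not a unit, then $s_2=0$.*
2. *If $T\equiv\eta^2\pmod4$, then $(s_2,s_3)=(S^{-1},S^{-1})$.*
3. *If $T\equiv-\eta^2\pmod 4$, then $(s_2,s_3)=(S^{-2},S^{-1})$. The Frey curve in case (c) is of this type.*
4. *For the Frey curve in case (b), $s_2=s_3+1$ and $s_3\notin\mathbb F_2$. Moreover $\sqrt{-1}\in M$.*

*In cases (b) and (c), the inertia group of $E$ at every prime above $2$ is the quaternion group of order $8$.*

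*Proof.* If $S\in\mathbb F_4$, then $\eta^3=1$ or $\eta^5=1$, which is false.

(1) Replacing $\tau$ by $1/\tau$ does not change the square class of $1+\tau+\tau^2$. So we may assume $2\mid\tau$. The three values of $\kappa$ are then $\zeta_3^i\tau/2$.

(2) Here $\tau\equiv\sigma^2\pmod 4$ with $\sigma^3=\eta$. By (3), the value of $\kappa$ at $(1-T)/(1-\tau)$ is
$$k=\frac{\sigma}{1+\sigma+\sigma^2}.$$
Put $s=\sigma+\sigma^{-1}=1+1/k$. Then $S=s^3+s=(1+k)/k^3$. The three values of $k$ are distinct, so they are the roots of $Z^3+Z/S+1/S$.

(3) By (3), the three values are $k+k^2=Sk^4$, with $k$ as in (2). This gives the formula. In case (c) we have $U\equiv-V\pmod 4$, so $T\equiv-\zeta\pmod4$.

(4) Here $T\equiv1$ and $b\equiv\pm\delta\pmod4$. The root $\tau\equiv1$ gives $\kappa(3)=1$. The other two roots give $\kappa(b)+\kappa(1-\zeta_3^{\pm1})$. By (3) these values are $\gamma$ and $\gamma+1$, where
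$$\gamma=\frac{\zeta}{1+\zeta}+\zeta_3\notin\mathbb F_4.$$
Thus $s_3=\gamma^2+\gamma$ and $s_2=s_3+1$.

In cases (b) and (c) we have $s_3\ne0$, so $M/W_2$ is biquadratic. The only subgroup of $\mathrm{SL}_2(\mathbb F_3)$ with projective image $(\mathbb Z/2)^2$ is the quaternion group. ∎

**Corollary 9.** *There is a prime $w_0\mid e$ at which the inertia group of $E$ is non-abelian of order $8$ or $12$. For every prime $\ell\geq5$, this group acts absolutely irreducibly on $E[\ell]$, and hence so does $G_{L(\zeta_\ell)}$.*

### 3.2. Modularity

A mod $5$ representation of $G_L$ is *decomposed generic* if there is a prime $\ell\neq5$, totally split in $L$, with the following property. At every prime above $\ell$ the representation is unramified, and the ratio of the Frobenius eigenvalues is not $\ell^{\pm1}$.

**Theorem 10** (Caraiani–Newton [4, §6.1]). *Let $L$ be a CM field with $\zeta_5\notin L$, and let $E/L$ be an elliptic curve. If $\bar\rho_{E,5}$ is decomposed generic and absolutely irreducible on $G_{L(\zeta_5)}$, then $E$ is modular.*

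Fix a character $\psi$ of $G_L$ of finite order with $\psi^\iota=\psi\chi$. To construct it, note that $\chi$ cuts out a biquadratic extension of $K$. Embed its Galois group in $\mathrm{PGL}_2(\mathbb C)$ and lift to an Artin representation by Tate's theorem. The lift is induced from a character $\psi$ of $G_L$ with the required property. This character depends only on $r$ and $e$.

**Proposition 11.** *There is a Hilbert newform $\mathfrak g$ over $K$ of parallel weight $2$ with $\rho_{\mathfrak g,p}|_{G_L}\cong\rho_{E,p}\otimes\psi$. The projectivization of $\bar\rho_{\mathfrak g,p}$ is $\mathbb P\bar\rho_{E,p}$.*

*Proof.* The Galois conjugates of $E$ are the Frey curves formed with the other choices of $\zeta$. There is an element of $G_{L(\zeta_5)}$ that acts with order $4$ on the $5$-torsion of all of them:

* in case (a), a generator of a pro-$2$ Sylow subgroup of inertia at a prime above $3$ (Lemma 7);
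* in case (b), an element of inertia at a prime above $2$ that moves $\sqrt{-1}$ (Lemma 8);
* in case (c), a generator of tame inertia at the prime above $r$, where $\Delta$ has valuation $3$.

The eigenvalues of this element have ratio $-1$. By Chebotarev's theorem, $\bar\rho_{E,5}$ is decomposed generic, with $\ell\equiv1\pmod5$. So $E$ is modular, by Corollary 9 and Theorem 10.

By Proposition 6(3), the cuspidal representation attached to $\rho_{E,p}\otimes\psi$ is invariant under $\iota$. It therefore descends to $K$ by cyclic base change [21]. Its archimedean parameters force parallel weight $2$. The last assertion follows from the uniqueness noted in §1.2. ∎

### 3.3. Level lowering

We use the following consequence of the work of Fujiwara, Jarvis and Rajaei [18]; see also Gee [16].

**Theorem 12.** *Let $K$ be totally real and let $p\ge7$ be unramified in $K$. Let $\bar\rho:G_K\to\mathrm{GL}_2(\overline{\mathbb F}_p)$ be modular and irreducible on $G_{K(\zeta_p)}$. Suppose that, at the primes above $p$, the representation $\bar\rho$ is finite flat and $\omega^{-1}\det\bar\rho$ is unramified. Then $\bar\rho$ arises from a newform of parallel weight $2$ whose level is prime to $p$ and bounded in terms of the prime-to-$p$ Artin conductor of $\bar\rho$.*

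For large $p$ this applies to $\bar\rho_{\mathfrak g,p}$, by Proposition 6 and Corollary 9. The prime-to-$p$ conductor of $\bar\rho_{\mathfrak g,p}$ is bounded in terms of $r$. Hence
$$\bar\rho_{\mathfrak g,p}\cong\bar\rho_{\mathfrak f,p}$$
for a newform $\mathfrak f$ in a finite set that depends only on $r$.

Suppose from now on that Theorem 3 fails. Then there is an infinite sequence of solutions with $p\to\infty$ for which the case (a), (b) or (c), the prime $w_0$ and the newform $\mathfrak f$ are all constant. We fix such a sequence.

### 3.4. Eichler–Shimura

**Proposition 13.** *Suppose that $\mathfrak f$ has no complex multiplication. Then there is an elliptic curve $E'/L$ without complex multiplication, and with an isogeny $\bar E'\to E'$ of degree $e$, such that $\bar\rho_{E',p}\cong\bar\rho_{E,p}$ for all but finitely many solutions in the sequence.*

*Proof.* **Rational traces.** Put $\varrho_\ell=\rho_{\mathfrak f,\ell}|_{G_L}\otimes\psi^{-1}$. Its trace at a good prime $w$ is a fixed algebraic number. Modulo primes above infinitely many $p$, this number is congruent to an integer of absolute value at most $Nw+1$. So it is an integer. In the same way, $\det\varrho_\ell$ is the cyclotomic character.

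**An elliptic curve.** By Corollary 9, $\mathfrak f$ is supercuspidal at the prime below $w_0$. It therefore occurs in the Jacobian of a Shimura curve over $K$ [5]. Twisting by $\psi^{-1}$, we obtain a simple abelian variety $B/L$ whose Tate module contains $\varrho_\ell$.

Since the traces are rational, Faltings' theorem shows that $\mathcal D=\operatorname{End}(B)\otimes\mathbb Q$ has centre $\mathbb Q$. It also shows that
$$V_\ell B\otimes\overline{\mathbb Q}_\ell=\varrho_\ell^{\,m},\qquad m=\dim B,\qquad m^2=[\mathcal D:\mathbb Q].$$
The division algebra $\mathcal D$ acts on $H_1(B,\mathbb Q)$, so $m\le2$.

Suppose $m=2$. Then $\mathcal D$ is an indefinite quaternion algebra, since $B$ has no complex multiplication. The Galois group acts through $(\mathcal D^{\rm op}\otimes\mathbb Q_\ell)^\times$. For $\ell\neq e$, the image of inertia at $w_0$ is finite and independent of $\ell$. Reducing modulo a large $p$ in the sequence identifies it with the group in Corollary 9.

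The $\mathbb Q_\ell$-span of this group is the quaternion algebra $(-1,-1)_{\mathbb Q_\ell}$ if $e=2$, and $(-1,-3)_{\mathbb Q_\ell}$ if $e=3$. This algebra is split because $\ell\neq e$. So $\mathcal D$ ramifies at no more than one place, which is impossible. Hence $B$ is an elliptic curve.

**The degree of the isogeny.** We have $\varrho_\ell^\iota\cong\varrho_\ell\otimes\chi$, so there is a cyclic isogeny $\nu':\bar B\to B$. Let $n$ be its degree. Since $\mathfrak f$ has no complex multiplication, there is a prime $\mathfrak q\nmid 6r$ of $K$ that is inert in $L$, good for $\mathfrak f$ and $B$, and has $a_{\mathfrak q}(\mathfrak f)\ne0$. Every Frey curve has good reduction at $\mathfrak q$.

In $\mathbb P\rho_{B,\ell}$, a Frobenius element at $\mathfrak q$ acts as the endomorphism $\nu'\circ\mathrm{Frob}$ of the reduced curve. This endomorphism has degree $n\,N\mathfrak q$. So its invariant $\mathrm{tr}^2/\det$ is $t'^2/(n\,N\mathfrak q)$, for an integer $t'\ne0$.

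For $E$, the same invariant is $t^2/(e\,N\mathfrak q)$, where $t$ is an integer with $t^2\le4e\,N\mathfrak q$. The two invariants are congruent modulo $p$, and so they are equal for large $p$. Thus $n=ek^2$ for an integer $k$.

Following Elkies [10], factor $\nu'$ as
$$\bar B\to B_1\to B_2\to B$$
with degrees $k$, $e$, $k$. The isogeny $\nu'$ is unique up to sign. So the subgroups involved are defined over $L$, and the conjugate of $\nu'$ is its dual up to sign. Conjugation therefore reverses the chain, and $B_1\cong\bar B_2$ over $\overline{\mathbb Q}$. Take for $E'$ the model of $B_2$ that is $L$-isogenous to $B$. ∎

## 4. Proof of Theorem 4

In this section $L$ is any CM field, and $p$ is large in terms of $L$ and $e$. In particular $p>31$, $p>e+1$, and $p$ is unramified in $L$.

Let $X/\mathbb Q$ be the modular curve attached to the normalizer of a Cartan subgroup of $\mathrm{GL}_2(\mathbb F_p)$, and let $J$ be its Jacobian. The curve $X$ classifies pairs $(E,\pm\alpha)$, where $\alpha$ is a trace zero endomorphism of $E[p]$ with $\alpha^2=\epsilon$. Here $\epsilon=1$ in the split case, and $\epsilon$ is a fixed non-square in the non-split case.

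In the split case $X=X_0(p^2)/w_{p^2}$. In the non-split case $J$ is isogenous to the new part of the Jacobian of that curve [7].

Let $\mathbb T\subset \operatorname{End}J$ be generated by the operators $T_\ell$ for $\ell\ne p$. Put
$$\mathfrak m=\bigl(p,\ T_\ell-\ell^3-\ell^{-2}\ :\ \ell\ne p\bigr),\qquad I=\bigcap_{n}\mathfrak m^n,\qquad \phi:J\to\tilde J=J/IJ .$$
Lemma 14 will show that $\mathfrak m$ is a proper ideal. By Krull's theorem, some element of $1+\mathfrak m$ kills $I$. Hence $\phi$ is injective on $J[\mathfrak m^\infty]$.

### 4.1. The cusps

All cusps of $X$ have width $p$. Each is represented by a Tate curve $\mathbb G_m/q^{\mathbb Z}$ with an endomorphism $\pm\alpha$ of its $p$-torsion.

The subgroup $\mu_p$ is an eigenline of $\alpha$ for exactly one cusp in the split case, and for none in the non-split case. That cusp is rational. The other $(p-1)/2$ cusps, which we call *irrational*, are permuted simply transitively by $\mathrm{Gal}(\mathbb Q(\zeta_p)^+/\mathbb Q)$. Write $\sigma_u$ for the automorphism $\zeta_p\mapsto\zeta_p^u$.

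The Weil pairing gives a non-degenerate quadratic form
$$\mathcal Q(x)=e_p(x,\alpha x)\in\mu_p,$$
defined up to inversion. Restricting $\mathcal Q$ to $\mu_p$ gives a Galois-equivariant bijection from the irrational cusps to $(\mu_p^{\otimes-1}\setminus\{0\})/\pm1$.

An isogeny of degree $e$ that transports $\alpha$ raises $\mathcal Q$ to the power $e$, and acts on $\mu_p$ by $\pm1$ or $\pm e$. It therefore sends an irrational cusp $c$ to $\sigma_e^{\pm1}c$.

Let $\mathcal C$ be the $p$-primary part of the cuspidal subgroup of $J$. It is finite by the Manin–Drinfeld theorem.

**Lemma 14.** *For an irrational cusp $c$, the class*
$$D_c=\sum_{u\in\mathbb F_p^\times}\omega^2(u)\,\sigma_uc\ \in\mathcal C$$
*is non-zero and lies in $J[\mathfrak m^\infty]$.*

*Proof.* The class $D_c$ generates the $\omega^{-2}$-eigenspace of $\mathcal C$. By the Eichler–Shimura relation, $T_\ell$ acts there as $\omega^{-2}(\ell)+\ell\omega^2(\ell)$. So it remains to show that this eigenspace is non-zero. We twist modular units in the manner of Soulé's cyclotomic elements.

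Let $\Theta$ be Kato's canonical function on an elliptic curve, with divisor $25(0)-E[5]$ [19, §1]. On the Tate curve it equals a monomial times $\gamma(x)^{25}/\gamma(x^5)$, where
$$\gamma(x)=\prod_{n\ge0}(1-q^nx)\prod_{n\ge1}(1-q^n/x).$$
For $\xi\in\mu_p\setminus\{1\}$, let $g_\xi$ be the product of $\Theta(x)$ over all $x\in E[p]$ with $\mathcal Q(x)=\xi^{\pm1}$. This is a modular unit on $X$, and $\sigma_ug_\xi=g_{\xi^u}$. Write $\mathcal Q=\zeta_p^{\,Q}$ and put
$$G=\prod_{k=1}^{(p-1)/2}g_{\zeta_p^k}^{\,k^2}.$$
The exponent of $\Theta(x)$ in $G$ is congruent to $Q(x)^2$ modulo $p$. Moreover $\sigma_uG\equiv G^{u^{-2}}$ modulo $p$-th powers of modular units.

At any cusp, write $x=q^{i/p}\zeta_p^k$. The order of $\Theta(x)$ in $q^{1/p}$ is an integer that depends only on $i$. Also $\sum_kQ(i,k)^2=0$ in $\mathbb F_p$, because the summand has degree at most $4$ in $k$. Hence $\operatorname{div}G=pD$ for a cuspidal divisor $D$. The class of $D$ lies in the $\omega^{-2}$-eigenspace of $\mathcal C$.

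Suppose that $D$ is principal. Then $G$ is a constant times $H^p$, for a modular unit $H$. Divide the $q$-expansions of $G$ and $H$ by their leading terms. The first then has coefficients in $\mathbb Z[\zeta_p]$. The second has bounded denominators, so it is also integral, by Gauss's lemma. The coefficient of $q^{1/p}$ in the normalized expansion of $G$ is therefore divisible by $p$.

By the product formula for $\gamma$, this coefficient is congruent modulo $p$ to
$$-2\,(25-5^{-4})\sum_{k\in\mathbb F_p}Q(1,k)^2\,\zeta_p^k .$$
The first factor is non-zero because $p>31$. The sum is divisible by $p$ only if $Q(1,k)^2$ is independent of $k$. This is false because $Q$ is non-degenerate. ∎

### 4.2. The descent

A superscript minus denotes the part on which $\iota$ acts as $-1$.

**Proposition 15.** *The group $\tilde J(L)^-$ is finite. Every newform occurring in $\tilde J$ has level $p^2$.*

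*Proof.* The variety $\tilde J$ is isogenous to a product of abelian varieties $A_h$ attached to newforms $h$. Each $h$ has a prime $\lambda\mid p$ with
$$\bar\rho_{h,\lambda}^{\,ss}=\omega^3\oplus\omega^{-2}.$$
Fix such a pair. We may assume that the full ring of integers of the Hecke field acts on $A_h$.

**Reduction at $p$.** For a twist of the Steinberg representation, the two characters of inertia modulo $\lambda$ have ratio $\omega^{\pm1}$. Here the ratio is $\omega^{\pm5}$. So $h$ has level $p^2$ and Atkin–Lehner sign $+1$, and there are two possibilities at $p$.

* The local component is a tame principal series $\pi(\beta,\beta^{-1})$. The sign equals $\beta(-1)$, so inertia acts with order dividing $(p-1)/2$.
* The local component is a tame supercuspidal with trivial central character. Then inertia acts with order dividing $p+1$.

Thus $A_h$ has good reduction over the tame extension $F/W_p$ of degree $n_0$, where $n_0=(p-1)/2$ or $n_0=p+1$.

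**Selmer groups.** Let $\Gamma$ be the Galois group of the maximal extension of $L$ unramified outside $p$. Choose $n\geq1$ such that $\lambda^n$ is principal. By scheme-theoretic closure, each $G_{\mathbb Q}$-subquotient $N$ of $A_h[\lambda^n]$ has a finite flat model over $\mathcal O_F$.

Let $\mathrm{Sel}(N)\subset H^1(\Gamma,N)^-$ consist of the classes that come from a torsor under this model, for every embedding $L\subset F$. The Kummer map embeds $A_h(L)^-/\lambda^n$ in $\mathrm{Sel}(A_h[\lambda^n])$.

An $F$-point of a finite $\mathcal O_F$-scheme is integral. It follows that a short exact sequence $0\to N_1\to N\to N_2\to0$ gives an exact sequence
$$\mathrm{Sel}(N_1)\to\mathrm{Sel}(N)\to\mathrm{Sel}(N_2).$$
So it suffices to prove that $\mathrm{Sel}(N)=0$ for the composition factors $N=\mathbb F_p(3)$ and $N=\mathbb F_p(-2)$.

**Global cohomology.** The groups $K_4(\mathcal O_L)$ and $K_5(\mathcal O_L)$ are finitely generated. By Borel [3], the first is finite. The second has rank $[K:\mathbb Q]$, which is also the rank of $K_5(\mathcal O_K)$. So $K_5(\mathcal O_L)^-$ is finite.

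By Soulé [29], $K_{6-i}(\mathcal O_L)\otimes\mathbb Z_p$ surjects onto $H^i(\Gamma,\mathbb Z_p(3))$ for $i=1,2$. Hence, for large $p$,
$$H^1(\Gamma,\mathbb F_p(3))^-=0\qquad\text{and}\qquad H^2(\Gamma,\mathbb F_p(3))=0 .$$
The first equality gives $\mathrm{Sel}(\mathbb F_p(3))=0$. By Poitou–Tate duality, the second shows that a class in $H^1(\Gamma,\mathbb F_p(-2))$ vanishes if it vanishes at all primes above $p$.

**The local condition for $\mathbb F_p(-2)$.** Let $\mathfrak p\mid p$. Restriction from $L_{\mathfrak p}$ to $F$ is injective on $H^1(\,\cdot\,,\mathbb F_p(-2))$, because $\omega^{-2}$ is ramified and $p\nmid n_0$. So it suffices to show that a class in $\mathrm{Sel}(\mathbb F_p(-2))$ vanishes over $F$.

If $n_0=(p-1)/2$, then $\omega^{-2}$ is trivial on $G_F$. Since $n_0<p-1$, the model is constant by Raynaud's theorem [26]. All its torsors are trivial, because the residue field is algebraically closed.

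Let $n_0=p+1$. By Oort–Tate [25], the model is
$$\operatorname{Spec}\mathcal O_F[Z]/(Z^p-aZ),\qquad 0\le \operatorname{ord}_Fa\le p+1.$$
The Galois group acts on its points by $\theta^{\operatorname{ord}_F a}$, where $\theta$ is the fundamental character of level one of $F$. Since $\omega=\theta^2$, we get $\operatorname{ord}_Fa=p-5$. Every torsor therefore has discriminant of valuation $p(p-5)$.

Suppose the class is non-zero over $F$. Over $W_p(\zeta_p)$ it is then a character of order $p$, with a ramification break $i$ satisfying $1\le i\le p$. Tame inertia acts on the $i$-th graded piece of the ramification filtration by $\omega^i$ [28, IV, §2]. So $i=p-3$.

Over $F$, the class thus defines a field extension of degree $p$ with upper break $u=(p+1)(p-3)/(p-1)$. By the conductor–discriminant formula, its discriminant has valuation
$$(p-1)(1+u)=p^2-p-4>p(p-5).$$
But the torsor is the spectrum of an order in this field. This is a contradiction. ∎

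### 4.3. End of the proof

The hypothesis of Theorem 4 gives a point $P=(E,\pm\alpha)\in X(L)$. Elements of $G_K\setminus G_L$ also normalize the Cartan subgroup. So the isogeny $\bar E\to E$ of degree $e$ carries the level structure of $\bar P$ to that of $P$. By Proposition 15, $\phi(P-\bar P)$ is a torsion point.

Suppose that $j(E)$ is not integral at a prime $\mathfrak q$ that is unramified over an odd rational prime $\ell$. We first show that the subgroup $\mu_p$ given by the Tate parametrization at $\mathfrak q$ is an eigenline of $\alpha$.

Suppose $\ell=p$. Then inertia at $\mathfrak q$ contains an element that preserves $\mu_p$ and whose eigenvalues have ratio different from $\pm1$. Such an element lies in the Cartan subgroup. It commutes with $\alpha$, so $\alpha$ preserves $\mu_p$.

Suppose $\ell\ne p$, and that $\mu_p$ is not an eigenline. Modulo a prime of $L(\zeta_p)$ above $\mathfrak q$, the points $P$ and $\bar P$ reduce to irrational cusps $c$ and $c'=\sigma_e^{\pm1}c$. This prime is odd, unramified over $\mathbb Q$, and good for $\tilde J$. Reduction is therefore injective on torsion, and
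$$\phi(c-c')=\phi(P-\bar P)\in\tilde J(L).$$
So $\phi(c-c')$ is fixed by every $\sigma_u$. Applying $\sum_u\omega^2(u)\sigma_u$ to its $p$-primary part gives
$$\bigl(1-\omega^{\mp2}(e)\bigr)\,\phi(D_c)=0 .$$
The first factor is a $p$-adic unit. This contradicts Lemma 14, since $\phi$ is injective on $J[\mathfrak m^\infty]$.

So $\mu_p$ is an eigenline, and we are in the split case. The other eigenline is generated by a unique $p$-th root $s$ of the Tate parameter of $E$. This line is stable under the local Galois group, so $s\in L_{\mathfrak q}$. The point $P$ is the image of the point with parameter $s$ in the open unit disc around the cusp $\infty$ of $X_0(p^2)$. Likewise $\bar P$ has a parameter $s'\in L_{\mathfrak q}$, and
$$\operatorname{ord}_{\mathfrak q}s'=e^{\pm1}\operatorname{ord}_{\mathfrak q}s. \tag{4}$$

Let $h=\sum a_nq^n$ be a newform occurring in $\tilde J$. Then $h\,dq/q$ is the pullback of an invariant differential on $\tilde J$. The corresponding $\ell$-adic logarithm vanishes on torsion points. On an open disc it is computed by termwise integration, also in the case of bad reduction [20, §3]. Therefore
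$$\sum_{n\ge1}\frac{a_n}{n}s^n=\sum_{n\ge1}\frac{a_n}{n}s'^n .$$
We have $a_1=1$, $\ell\ge3$ and $|s|,|s'|\le|\ell|$. So the two sides have absolute values $|s|$ and $|s'|$. This contradicts (4). ∎

## 5. Proof of Theorem 3

We return to the sequence of solutions fixed in §3.3.

**Proposition 16.** *The newform $\mathfrak f$ has complex multiplication.*

*Proof.* Suppose not, and let $E'$ be as in Proposition 13. Let $T'\in L^\times$ be the parameter of its isogeny of degree $e$ to $\bar E'$. The conjugate isogeny is the dual up to sign, so
$$T'\,\bar T'=1 .$$
Thus $T'$ has absolute value $1$ at every archimedean place. Also $T'\ne\pm1$, since these values give the CM invariants $j=1728,\,8000$ for $e=2$ and $j=0,\,54000$ for $e=3$.

Take a solution in the sequence with $p$ large in terms of $E'$. By Proposition 6, inertia at any $w\nmid p$ acts on $E[p]$ with order prime to $p$. The same then holds for $E'[p]$, so $E'$ has potentially good reduction everywhere. By the formulas for $j$, the number $T'$ is a unit away from $e$. Moreover $E$ and $E'$ have the same inertia groups at the primes above $6r$, as quotients of inertia.

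**Case (a).** Let $w\mid2$. The curve $E$ has good reduction at $w$, and the reduction is supersingular because $T\equiv1\pmod 2$. So $E'$ also has good reduction at $w$. The two Frobenius traces are congruent modulo $p$, hence equal. Thus $E'$ is supersingular at $w$.

It follows that $\operatorname{ord}_wj(E')$ is positive, and it is divisible by $3$ because $j=c_4^3/\Delta$. From $j(E')=27(T'-1)(1-9T')^3/T'$ we get
$$\operatorname{ord}_w(T'-1)\ge3\qquad(w\mid 2).$$

Let $w\mid3$. The inertia group of $E'$ has order divisible by $4$, so $\operatorname{ord}_wj(E')>0$. The same formula gives $|\operatorname{ord}_wT'|\le2$. Also $\operatorname{ord}_{\bar w}T'=-\operatorname{ord}_wT'$. Hence the denominator ideal of $T'$ has norm at most $3^{r-1}$.

Combining the estimates at $2$, at $3$ and at infinity, we obtain
$$(8/3)^{r-1}\le\bigl|N_{L/\mathbb Q}(T'-1)\bigr|\le2^{r-1},$$
which is false.

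**Cases (b) and (c).** At each prime above $2$, the curves $E$ and $E'$ have the same biquadratic field $M$. So $T'$ is a cube in $W_2$, and the two curves have the same pair $(s_2,s_3)$. By parts (3) and (4) of Lemma 8,
$$s_2\ne0\qquad\text{and}\qquad s_2\neq s_3 .$$

By part (1), $T'$ is a unit above $2$. So $T'$ is a global unit whose conjugates all have absolute value $1$. By Kronecker's theorem it is a root of unity. Hence $T'=\pm\eta^2$ for a primitive $r$-th root of unity $\eta$. Part (2) excludes the plus sign. So $T'=-\eta^2$ and $(s_2,s_3)=(S^{-2},S^{-1})$.

In case (b), the relation $s_2=s_3+1$ now gives $S\in\mathbb F_4$, which is false.

In case (c), both $T'$ and $1-T'$ are units at the prime above $r$. The quadratic twist of $E'$ with $(a,b)=(2,\,1/(1-T'))$ has good reduction there. So the inertia group of $E'$ at this prime has order at most $2$. That of $E$ has order $4$, a contradiction. ∎

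*Proof of Theorem 3.* By Proposition 16, the irreducible representation $\bar\rho_{\mathfrak f,p}$ is induced from a quadratic extension of $K$. By Proposition 11, the image of $\mathbb P\bar\rho_{E,p}$ is then a dihedral subgroup of $\mathrm{PGL}_2(\mathbb F_p)$ of order prime to $p$. Such a subgroup normalizes a Cartan subgroup.

For large $p$, Theorem 4 shows that $j(E)$ is integral away from $2r$. But $E$ has multiplicative reduction above some prime $q\equiv1\pmod r$, by Proposition 6(2). So the infinite sequence of §3.3 does not exist. ∎

## 6. Proof of Theorem 1 and Corollary 2

*Proof of Theorem 1.* Let $(x,y,z)$ be a non-trivial primitive solution with $p$ large. If $y$ is even, apply Theorem 3(a) to $(U,V)=(x^2,y^3)$. If $x$ is even, apply Theorem 3(b) to $(U,V)=(y^3,x^2)$.

Suppose that $x$ and $y$ are odd, and put $(U,V)=(y^3,x^2)$. Then $dz^p$ is even. Since $d\not\equiv2\pmod4$, it is divisible by $4$. The factor $(U^r+V^r)/(U+V)$ is odd, so $4\mid U+V$. By Theorem 3(c), it remains to exclude $r\mid U+V$.

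In that case $r\mid z$. Consider the usual Frey curve over $\mathbb Q$ of signature $(2,3,p)$ [8]:
$$Y^2=X^3+3y^rX-2x^r,\qquad \Delta=-1728\,d\,z^p.$$
It has multiplicative reduction at $r$. Its mod $p$ representation is irreducible by Mazur's isogeny theorem. By modularity and Ribet's theorem [27], this representation arises from a newform $f$ of weight $2$ and level dividing $2^83^5d$. This level is prime to $r$, so
$$a_r(f)\equiv\pm(r+1)$$
modulo a prime above $p$. There are finitely many such $f$, and $|a_r(f)|\le2\sqrt r<r+1$. Hence $p$ is bounded. ∎

*Proof of Corollary 2.* By Theorem 1, every prime factor $p$ of $n$ is at most $B_{r,d}$. For each such $p$ the signature $(2r,3r,p)$ is hyperbolic. So there are finitely many pairs $(x,y)$, by Darmon and Granville [8].

The case $|x|=|y|=1$ gives $dz^n\in\{0,2\}$, which is impossible. In every other case, §2.1 shows that $z$ has a prime factor congruent to $1$ modulo $r$. So $|z|>1$, and each pair $(x,y)$ gives finitely many pairs $(z,n)$. ∎
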